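\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Lv}[1]{\mathcal{L}_{#1}}
\newcommand{\Tv}[1]{\mathcal{T}_{#1}}
\newcommand{\dia}[1]{\langle #1\rangle}
\newcommand{\mn}[1]{\mathsf{#1}}
\newcommand{\EF}{\mathsf{EF}\,}
\newcommand{\AG}{\mathsf{AG}\,}
\newcommand{\sig}{\mathrm{sig}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\claim}[1]{\smallskip\noindent\textit{#1}}

\title{Alternation Depth Is Undecidable:\\ Definitions and Interpolants in the Levels\\ of the Modal $\mu$-Calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every valid implication of the modal $\mu$-calculus has a Craig interpolant, but
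the interpolant may need more alternations of least and greatest fixpoints than
the implication. We show that the existence of interpolants and explicit
definitions of bounded alternation depth is undecidable. For interpolants this
holds for every bound $n\geq 1$, and for definitions for every $n\geq 2$. Our main
result is that, for every $n\geq 2$, it is undecidable whether a formula of
alternation depth $n+1$ is equivalent to one of alternation depth at most $n$. Hence
the least alternation depth needed to express a property is not computable, which
answers a long-standing question about the $\mu$-calculus. We also show that it is
undecidable whether two regular languages of infinite trees can be separated in
weak monadic second-order logic.
\end{abstract}

\section{Introduction}

A \emph{Craig interpolant} for $\varphi\Rightarrow\psi$ is a formula that follows
from $\varphi$, implies $\psi$, and uses only their common symbols. An
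\emph{explicit definition} of a symbol is a formula that avoids this symbol and is
equivalent to it under given assumptions. In a logic with the Craig and Beth
properties, a validity check tells whether such formulas exist. Artale, Jung,
Mazzullo, Ozaki, and Wolter~\cite{AJMOW} studied their existence as a decision
problem for logics in which these properties fail. They proved it decidable for
description and modal logics with nominals or role inclusions, and they asked how
generally decidability of validity carries over to interpolant existence.

In this article we consider these problems for the levels of the modal
$\mu$-calculus~\cite{Kozen}. Let $\Lv n$ be the set of formulas of
\emph{alternation depth} at most $n$, that is, with at most $n$ mutually dependent,
alternating least and greatest fixpoints. Alternation depth is the standard measure
of how complicated a formula is. It governs the exponent in the classical model
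checking algorithm~\cite{EL}, and the levels $\Lv n$ form a strict
hierarchy~\cite{Bradfield,Lenzi,Arnold}. The full calculus has Craig
interpolation~\cite{DH}, and so does the alternation-free fragment
$\Lv1$~\cite{MV}. It is thus natural to ask when an interpolant or a definition can
be found in $\Lv n$.

A special case of this question is much older. An interpolant for
$\varphi\Rightarrow\varphi$ is just a formula equivalent to $\varphi$. Whether one
can compute the least alternation depth of a formula equivalent to a given one is a
basic open problem about the $\mu$-calculus; see~\cite{BW,FMS} for background. Our
first main result gives a negative answer.

\begin{theorem}\label{thm:A}
Let $n\geq 2$. It is undecidable whether a formula of $\Lv{n+1}$ is equivalent to a
formula of $\Lv n$.
\end{theorem}

The second concerns the two existence problems.

\begin{theorem}\label{thm:B}
(1) For $n\geq 1$, it is undecidable whether an implication between formulas of
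$\Lv2$ has an interpolant in $\Lv n$.
(2) For $n\geq 2$, it is undecidable whether a proposition that is implicitly
defined by a formula of $\Lv n$ has an explicit definition in $\Lv n$.
\end{theorem}

So $\Lv1$ and the full calculus have interpolation, while every level in between has
an undecidable interpolant existence problem. We point out two limits of
Theorem~\ref{thm:A}. It leaves out $n=1$, and it does not settle membership in the
one-sided classes $\Sigma_n$ and $\Pi_n$, which also prescribe the kind of the
outermost fixpoint.

\paragraph{Method.} We ask whether a formula of $\Lv n$ separates a given pair of
tree automata. The core of the proof is a \emph{compression} step. It replaces a
succinctly described pair by an exponentially smaller one. The small pair is
separable if the large one is, but it defeats one more layer of formulas. A run of
the large automaton is written into the tree as hidden bits. Its correctness is split
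into many small checks, which are performed on different, indistinguishable trees.

For this to work, the hidden bits must agree across these trees although a separator
cannot simply look at them. We represent each bit by a subtree in which parity games
and further instances of the large pair are nested in a well-founded way. If the large
pair has a separator, that separator can be used to read all the bits. If it has none,
a diagonal argument hides them from more and more formulas. Finally, a self-referential
construction repeats the compression until a given Turing machine halts.

\paragraph{Overview of the Paper.} Section~\ref{sec:rw} discusses related work,
Section~\ref{sec:pre} fixes notation, and Section~\ref{sec:main} states the results
precisely. Section~\ref{sec:tests} develops tools for proving that trees are
indistinguishable. Section~\ref{sec:gates} shows how to share hidden bits, and
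Section~\ref{sec:compress} contains the compression. The main results are derived in
Section~\ref{sec:proofs} and some consequences in Section~\ref{sec:cons}.

\section{Related Work}\label{sec:rw}

Following~\cite{AJMOW}, interpolant existence has been studied for many logics;
see the survey~\cite{KWZ} and, for the computation of interpolants,~\cite{JKW}. It is
decidable for the guarded and two-variable fragments~\cite{JW} and undecidable for
two-variable logic with two equivalence relations~\cite{WZ}. In the $\mu$-calculus,
forgetting propositions can raise the alternation depth arbitrarily~\cite{DL}.

Decidability results for the alternation hierarchy concern low levels or restricted
inputs. One can decide expressibility without fixpoints~\cite{Otto}, separability
without fixpoints~\cite{JK}, and expressibility with one kind of
fixpoint~\cite{KW}. Expressibility in $\Lv1$ is decidable for B\"uchi
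automata~\cite{CKLV,SW}, and the alternating index is computable for game
automata~\cite{FMS}. Separability by deterministic and by game automata is
decidable~\cite{CS}. For finite trees, Boja\'nczyk~\cite{Boj}, building on
Kopczy\'nski~\cite{Kop}, proved that separability by deterministic tree-walking
automata is undecidable. His proof rests on a rotation property of those automata and
does not apply here.

Our proof borrows several ideas. Lemma~\ref{lem:diag} adapts Arnold's diagonal proof
of the strictness of the hierarchy~\cite{Arnold}. The closest earlier result is due to
Santocanale and Arnold~\cite{SA}: for $n\geq2$, some properties expressible in both
$\Sigma_{n+1}$ and $\Pi_{n+1}$ are not expressible in $\Lv n$. Our undecidable
instances lie in this gap or just below it. Distributing the verification of a
computation over many indistinguishable trees is the idea behind the lower bounds
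in~\cite{AJMOW}. Deriving undecidability from compression and self-reference is known
from fixed-point tilings~\cite{DRS} and from $\mathrm{MIP}^*=\mathrm{RE}$~\cite{MIP};
it is presented as a general method in~\cite{MNY}.

\section{Preliminaries}\label{sec:pre}

\paragraph{Formulas.} We use the $\mu$-calculus with two modalities and remove the
second one in Section~\ref{sec:cons}. Formulas are built from $\top$, $\bot$,
propositions, negated propositions, and fixpoint variables using $\wedge$, $\vee$,
$\dia d$ and $[d]$ for $d\in\{0,1\}$, $\mu X$, and $\nu X$. A \emph{sentence} has no
free fixpoint variables, and its negation is the dual sentence. We use the following
standard facts~\cite{BW}. Validity is decidable. Sentences are invariant under
bisimulation, so entailments can be checked on trees. Truth is described by a parity
game between Eve and Adam, and parity games are determined. Eve wins an infinite play
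iff the largest priority occurring infinitely often is even.

We write $\Diamond\varphi$ for $\dia0\varphi\vee\dia1\varphi$ and $\EF\varphi$ for
$\mu X.(\varphi\vee\Diamond X)$; their duals are $\Box$ and $\mathsf{AG}$. For a word
$\sigma\in\{0,1\}^*$, $\dia\sigma$ and $[\sigma]$ are the corresponding sequences of
modalities. The truth value of $\varphi$ at $v$ is $\varphi(v)\in\{0,1\}$. The formula
$(\varphi=b)$ is $\varphi$ if $b=1$ and $\neg\varphi$ if $b=0$. The set of propositions
in $\varphi$ is $\sig(\varphi)$.

Assume that no variable is bound twice. Write $X\sqsubset Y$ if $X$ is free in the
subformula that binds $Y$. The \emph{alternation depth}~\cite{Niw,BW} of a formula is
the largest length of a sequence $X_1\sqsubset^+\dots\sqsubset^+X_r$ in which
$\mu$-variables and $\nu$-variables alternate. The set $\Lv n$ of sentences of
alternation depth at most $n$ is closed under Boolean operations, under modalities, and
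under substituting members of $\Lv n$ for propositions. For sentences $\alpha,\beta$,
\[
\mn{Inf}(\alpha,\beta)=\nu X.\mu Y.\bigl(\alpha\wedge((\beta\wedge\Diamond X)\vee\Diamond Y)\bigr)
\]
says that some infinite path stays in $\alpha$ and visits $\beta$ infinitely often.

\paragraph{Trees and automata.} From now on we fix $n\geq1$ and put $D=2n+1$. A
\emph{tree} over a finite alphabet may be infinite and may branch arbitrarily. Every node
carries one letter and every edge a \emph{direction} $0$ or $1$. We view trees as Kripke
structures whose propositions are the letters, and we often identify a node with its
subtree. A tree is \emph{binary} if each node is a leaf or has exactly one child in each
direction.

An \emph{automaton} has finitely many states and rules of the forms
\[
q\to a\qquad\text{and}\qquad q\xrightarrow{j}a(q_0,q_1),
\]
where $a$ is a letter and $j\in\{0,\dots,D\}$ is a \emph{priority}. A \emph{run from
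$q$} assigns rules to nodes, starting with a rule for $q$ at the root. A node with a rule
of the first form is a leaf with letter $a$. A node with a rule of the second form has
letter $a$ and at least one child in each direction, and \emph{all} its children in
direction $d$ get rules for $q_d$. The run is \emph{accepting} if on every infinite path
the largest priority occurring infinitely often is even. The \emph{language} of $q$ is
the set of trees with an accepting run from $q$. If priorities are marked by
fixpoint-free formulas $\mn{pr}_j$, then acceptance is expressed in $\Lv2$ by
\begin{equation}\label{eq:acc}
\bigwedge_{j\text{ odd}}\neg\EF\mn{Inf}\Bigl(\neg\bigvee_{i>j}\mn{pr}_i,\ \mn{pr}_j\Bigr).
\end{equation}

\section{Main Results}\label{sec:main}

\begin{definition}
\emph{$\Lv n$-expressibility} asks whether a given sentence is equivalent to one in
$\Lv n$. \emph{$\Lv n$-interpolant existence} asks, given $\varphi$ and $\psi$, whether
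some $\chi\in\Lv n$ with $\sig(\chi)\subseteq\sig(\varphi)\cap\sig(\psi)$ satisfies
$\varphi\models\chi$ and $\chi\models\psi$. \emph{$\Lv n$-definition existence} asks,
given $\varphi$ and a proposition $p$, whether some $\chi\in\Lv n$ with
$\sig(\chi)\subseteq\sig(\varphi)\setminus\{p\}$ satisfies
$\varphi\models p\leftrightarrow\chi$.
\end{definition}

We say that $\varphi(p)$ \emph{implicitly defines} $p$ if
$\varphi(p)\wedge\varphi(p')\models p\leftrightarrow p'$ for a fresh $p'$. All three
problems are recursively enumerable, since validity is decidable. We show that they are
complete for this class.

\begin{theorem}\label{thm:expr}
For $n\geq2$, the halting problem reduces to $\Lv n$-expressibility of sentences in
$\Lv{n+1}$ over a fixed finite set of propositions.
\end{theorem}

\begin{theorem}\label{thm:int}
For $n\geq1$, the halting problem reduces to $\Lv n$-interpolant existence for sentences
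in $\Lv2$.
\end{theorem}

\begin{theorem}\label{thm:def}
For $n\geq2$, the halting problem reduces to $\Lv n$-definition existence for sentences
$\varphi\in\Lv n$ that implicitly define $p$.
\end{theorem}

All three rest on Theorem~\ref{thm:fix} below, which is about separating the languages of
two states of an automaton. Its proof needs separation for more than two languages.

\begin{definition}
A finite family $(L_u)_{u\in I}$ of tree languages is \emph{separable} if there are
$\theta_u\in\Lv n$ such that every tree in $L_u$ satisfies $\theta_u$, and no tree in
$\bigcup_uL_u$ satisfies all the $\theta_u$.
\end{definition}

A pair $(K_0,K_1)$ is separable iff some sentence of $\Lv n$ is true on $K_1$ and false
on $K_0$.

\section{Indistinguishability}\label{sec:tests}

We first divide $\Lv n$ into layers. All trees in the lemmas of this section are binary.

A \emph{simple test} is a finite graph with an initial vertex. Each vertex has a priority
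in $\{1,\dots,n\}$ and is one of the following: a choice of Eve or of Adam between two
successors, a move in direction $d$ with one successor, or an \emph{atom}. On a tree it
defines a parity game whose positions are pairs of a node and a vertex. A move leads to the
$d$-child, and Eve loses if there is none. At an atom the play ends, and Eve wins iff the
atom holds at the current node. The test \emph{holds} at a node if Eve wins from that node
and the initial vertex.

Let $\Tv0=\{\top,\bot\}$. The set $\Tv{k+1}$ consists of the Boolean combinations of members
of $\Tv k$ and of simple tests with the following atoms: letters, the property of being a
leaf, negations of these, and members of $\Tv k$. The members of the $\Tv k$ are called
\emph{tests}. For a set $\Phi$ of tests, $t\equiv_\Phi t'$ means that the roots of $t$ and
$t'$ satisfy the same tests from $\Phi$. We call $\Phi$ \emph{closed} if it contains the
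Boolean constituents of its members and, with each simple test, the tests that occur as its
atoms and its variants with other initial vertices. Every finite subset of $\Tv k$ extends
to a finite closed one.

\begin{definition}
A family $(L_u)_{u\in I}$ is \emph{$k$-inseparable} if for every finite
$\Phi\subseteq\Tv k$ there are binary trees $t_u\in L_u$, $u\in I$, that are pairwise
$\equiv_\Phi$-equivalent.
\end{definition}

By the next lemma, a family that is $k$-inseparable for all $k$ is not separable.

\begin{lemma}\label{lem:tests}
Over binary trees, every sentence of $\Lv n$ is equivalent to a test.
\end{lemma}
\begin{proof}
This is the usual translation to alternating automata~\cite{Wilke}. Link each variable in
the syntax tree to its binder, and treat the strongly connected components of this graph
bottom-up. In a component with a cycle, let $X$ be the outermost bound variable. Every other
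variable $Y$ bound there has $X\sqsubset^+Y$. Let $c(Y)<n$ be the largest number of changes
between $\mu$ and $\nu$ along a $\sqsubset^+$-chain from $X$ to $Y$, with $c(X)=0$. Give the
binder of $Y$ priority $n-c(Y)$, and all other vertices priority $1$. Priorities do not
increase along $\sqsubset$, and their parity determines the kind of a binder. So they
describe the evaluation game of either the formula or its negation. Hence every vertex of
the component is given by a simple test or the negation of one, with atoms from lower
components.
\end{proof}

\begin{lemma}[Replacement]\label{lem:repl}
Let $\Phi$ be closed. Obtain $t'$ from $t$ by replacing the subtrees at pairwise
incomparable nodes with $\equiv_\Phi$-equivalent trees. At every node that is not strictly
below one of these nodes, the same tests from $\Phi$ hold in $t$ and $t'$.
\end{lemma}
\begin{proof}
We use induction on tests. For a simple test, stop each play when it reaches one of the
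selected nodes, and award it to the player who wins from there. By determinacy, this does not
change the winner. The stopped games on $t$ and $t'$ are the same: the awards agree because
$\Phi$ is closed, and the atoms agree by induction.
\end{proof}

A \emph{substitution} $\sigma$ gives, for each letter $a$, a tree that replaces the leaves
with letter $a$, and a tree with two holes that replaces the inner nodes with letter $a$. The
holes are distinct from the root and receive the images of the two children.

\begin{lemma}[Substitution]\label{lem:subst}
For every substitution $\sigma$ and $\psi\in\Tv k$ there is $\psi^\sigma\in\Tv k$ such that,
for all $t$, $\sigma(t)$ satisfies $\psi$ iff $t$ satisfies $\psi^\sigma$.
\end{lemma}
\begin{proof}
Call a node of a replacing tree \emph{active} if it is a proper ancestor of a hole. There are
finitely many active nodes, and the subtrees at all other non-hole nodes do not depend on $t$.
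By induction on $k$ we construct, for every active node $z$ of the tree for $a$, a test
$\psi_{a,z}\in\Tv k$. It holds at an inner $a$-node $v$ of $t$ iff $\psi$ holds at the copy of
$z$ that arises from $v$.

For a simple test, use vertices $(q,a,z)$ with the priority of $q$. A move between active nodes
stays at $v$. A move into the hole for direction $d$ becomes a move in direction $d$, followed by
a case distinction on the letter of the new node and on whether it is a leaf. A play that enters
a subtree not depending on $t$ ends with the known winner. Atoms are translated by induction,
and auxiliary vertices get priority $1$. The same case distinction at the root gives
$\psi^\sigma$. For $k=0$ take $\psi^\sigma=\psi$.
\end{proof}

We now introduce trees that can be evaluated in $\Lv n$ but gain one layer over their inputs.
They use the alphabet
\[
\Lambda=\{\mn{const}_0,\mn{const}_1,\mn{not},\mn g\}\cup\{\mn{or}_j,\mn{and}_j\mid1\leq j\leq n\}.
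\]
Nodes with letter $\mn g$ are called \emph{gates}. Let $\mn{ar}$ be the disjunction of all
$\mn{or}_j$ and $\mn{and}_j$. Let $\eta_j$ be $\nu$ for even $j$ and $\mu$ for odd $j$, and put
\[
W(\vartheta)=\eta_nX_n\cdots\eta_1X_1.\Bigl((\neg\mn{ar}\wedge\vartheta)\vee
\bigvee_j(\mn{or}_j\wedge\Diamond X_j)\vee\bigvee_j(\mn{and}_j\wedge\Box X_j)\Bigr).
\]
This is the standard formula for parity games~\cite{EJ}. It says that Eve wins when she moves at
$\mn{or}_j$, Adam moves at $\mn{and}_j$, both letters have priority $j$, and a play that reaches
any other letter ends and is won by Eve iff $\vartheta$ holds there. For a sentence $\xi$, put
\[
\mn{Val}(\xi)=W\bigl(\gamma\vee(\mn{not}\wedge\dia0\neg W(\gamma))\bigr),
\qquad\text{where }\gamma=\mn{const}_1\vee(\mn g\wedge\dia0\xi).
\]
If $\xi\in\Lv n$, then $\mn{Val}(\xi)\in\Lv n$.

A \emph{circuit} $P$ is a possibly infinite binary tree with inner letters $\mn{or}_j$,
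$\mn{and}_j$, $\mn{not}$, whose leaves are holes or $\mn{const}_0$, and which has at most one
$\mn{not}$ on each path. A \emph{valuation} $\alpha$ maps holes to bits. The \emph{value}
$P(\alpha)$ is the truth value of $\mn{Val}(\bot)$ after putting $\mn{const}_{\alpha(h)}$ in each
hole $h$. Given trees $y_0,y_1$, we write $P[\alpha;y_0,y_1]$ for the result of putting
$y_{\alpha(h)}$ there instead.

\begin{lemma}[Diagonalization]\label{lem:diag}
For every finite $\Phi\subseteq\Tv{k+1}$ there are a finite closed $\Psi\subseteq\Tv k$ and a
circuit $P$ with the following property. Whenever $y_0\equiv_\Psi y_1$, there are valuations
$\alpha_0,\alpha_1$ with $P(\alpha_b)=b$ and
$P[\alpha_0;y_0,y_1]\equiv_\Phi P[\alpha_1;y_0,y_1]$.
\end{lemma}
\begin{proof}
Choose simple tests $\psi_1,\dots,\psi_r$, $r\geq1$, and a finite closed $\Psi\subseteq\Tv k$
that contains all tests occurring as their atoms, such that the members of $\Phi$ are Boolean
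combinations of the $\psi_i$ and of members of $\Psi$. We write finite disjunctions and
conjunctions of circuits using $\mn{or}_1$ and $\mn{and}_1$. Let $U$ be the infinite circuit with
\[
U=\text{hole}\ \vee\bigvee_{o\in\{\mn{or}_j,\mn{and}_j\mid1\leq j\leq n\}}\bigl(\text{hole}\wedge o(U,U)\bigr).
\]
We call the first hole the \emph{exit} of this copy of $U$ and the others its \emph{guards}. Let
\[
P=\bigvee_{\tau\in\{0,1\}^r}\bigl(h_\tau\wedge S_{\tau,1}\wedge\dots\wedge S_{\tau,r}\bigr),
\]
where $h_\tau$ is a hole and $S_{\tau,i}$ is $U$ if $\tau_i=1$, and $\mn{not}(U,\mn{const}_0)$
otherwise.

Let $y_0\equiv_\Psi y_1$, and abbreviate $P[\alpha;y_0,y_1]$ by $P[\alpha]$. By
Lemma~\ref{lem:repl}, the truth of tests from $\Psi$ at nodes of $P$ does not depend on $\alpha$.
Consider the game of $\psi_i$ on $P[\alpha]$, stopped at the holes as in the proof of that lemma.
It depends on $\alpha$ in one respect only: the winner of a final position at a hole $h$ is a
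function of $\alpha(h)$. Let $\tau(\alpha)\in\{0,1\}^r$ list the truth values of the $\psi_i$ on
$P[\alpha]$, and let $Z=\{\tau(\alpha)\mid P(\alpha)=0\}$.

We define a particular valuation $\alpha$. Put $\alpha(h_\tau)=1$ iff $\tau\in Z$. The topmost copy
of $U$ in $S_{\tau,i}$ \emph{represents} the initial position of the game of $\psi_i$. If a copy
represents a final position, its exit gets $1$ iff Eve wins that position. If it represents another
position, of priority $j$, let $o$ be $\mn{and}_j$ if the position is a choice of Adam, and
$\mn{or}_j$ otherwise. Then the guard of $o$ gets $1$, and the two copies below $o$ represent the
successors of the position; they represent the same one if there is only one. All remaining holes
get $0$.

This definition refers to $\alpha$ itself, but it is a recursion on depth. A position reached after
$s$ steps is at a node of depth at most $s$. A copy that represents it is nested in $s$ other copies,
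so its exit has depth greater than $s$.

In a copy of $U$ that represents a non-final position, a player who deviates from the way to the
selected letter $o$ loses. All auxiliary letters have the least priority. So Eve wins from the topmost
copy in $S_{\tau,i}$ iff $\psi_i$ holds on $P[\alpha]$. It follows that $P(\alpha)=1$ iff
$\tau(\alpha)\in Z$. Now $P(\alpha)=0$ is impossible, as it would put $\tau(\alpha)$ into $Z$. Hence
$P(\alpha)=1$, and $\tau(\alpha)=\tau(\alpha_0)$ for some $\alpha_0$ with $P(\alpha_0)=0$. Take
$\alpha_1=\alpha$.
\end{proof}

\section{Sharing Hidden Bits}\label{sec:gates}

Let $\Sigma$ be an alphabet with two \emph{hidden letters} $\mn h_0,\mn h_1$, which occur only at leaves
or not at all. We write $t[x_0,x_1]$ for the result of replacing each leaf $\mn h_b$ of $t$ by $x_b$, and
$\pi t$ for $t[\mn h_0,\mn h_0]$. Thus $\pi$ erases the hidden bits.

Let $B_u$, $u\in I$, be automata over $\Sigma$ with disjoint sets of states. Each has two distinguished
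states $s_{u,0},s_{u,1}$ with languages $L_{u,0},L_{u,1}$. The \emph{gate construction} takes a fresh copy
of $\Lambda$ and extends each $B_u$ to an automaton over $(\Sigma\setminus\{\mn h_0,\mn h_1\})\cup\Lambda$.
It adds states $q^i_c$, private to $u$, for $i\in\{1,2\}$ and $c\in\{0,1,*\}$. Here $c$ is a claim about
the value of a circuit, $*$ makes no claim, and $i=2$ allows one more negation. With $\bar0=1$, $\bar1=0$,
and $\bar *=*$, the new rules are
\begin{align*}
q^i_1&\xrightarrow{j}\mn{or}_j(q^i_1,q^i_*)\mid\mn{or}_j(q^i_*,q^i_1)\mid\mn{and}_j(q^i_1,q^i_1),\\
q^i_0&\xrightarrow{j+1}\mn{and}_j(q^i_0,q^i_*)\mid\mn{and}_j(q^i_*,q^i_0)\mid\mn{or}_j(q^i_0,q^i_0),\\
q^i_*&\xrightarrow{0}\mn{or}_j(q^i_*,q^i_*)\mid\mn{and}_j(q^i_*,q^i_*),
\qquad\qquad q^2_c\xrightarrow{0}\mn{not}(q^1_{\bar c},q^1_*),\\
q^i_c&\to\mn{const}_b\quad\text{and}\quad q^i_c\xrightarrow{D}\mn g(s_{u,b},q^2_b)
\qquad\text{for }b\in\{0,1\},\ c\in\{b,*\}.
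\end{align*}
Finally, each old rule $q\to\mn h_b$ is replaced by copies of all rules for $q^2_b$, with $q$ on the left.
Let $V_{u,b}$ be the language of the state $q^2_b$ for $u$. In a run, a gate with the rule
$\mn g(s_{u,b},q^2_b)$ is said to have \emph{bit} $b$.

Call a tree \emph{grounded} if no path contains infinitely many gates. Write $v'\prec v$ if $v'$ lies
strictly below some gate of the subtree at $v$. In a grounded tree, $\prec$ is well-founded.

\begin{lemma}\label{lem:struct}
Fix an accepting run on a tree $t\in V_{u,b}$.
\begin{enumerate}
\item The tree $t$ is grounded.
\item If a gate has bit $\beta$, then its $1$-children are in $V_{u,\beta}$. Each of its $0$-children arises
from a tree in $L_{u,\beta}$ by replacing every leaf $\mn h_c$ with some tree in $V_{u,c}$.
\item If the truth value of $\dia0\xi$ at each topmost gate is the bit of that gate, then $\mn{Val}(\xi)$ has
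truth value $b$ on $t$.
\end{enumerate}
Conversely, $\mn{const}_b\in V_{u,b}$. If $t_b\in L_{u,b}$ and $x_b\in V_{u,b}$ are binary and
$y_b=\mn g(t_b[x_0,x_1],x_b)$ for $b=0,1$, then $P[\alpha;y_0,y_1]\in V_{u,P(\alpha)}$ for all circuits $P$
and valuations $\alpha$.
\end{lemma}
\begin{proof}
Point~1 holds because $D$ is the largest priority and is odd. Point~2 is immediate from the rules. For
Point~3, from a node with claim $1$ Eve can keep the play on nodes with claim $1$, and by acceptance she wins
all such infinite plays. The same holds for Adam and claim $0$, where priorities are shifted by one. At
constants and topmost gates, $\gamma$ agrees with the claim. So $W(\gamma)$ agrees with the claim at the nodes
below a $\mn{not}$, and then $\mn{Val}(\xi)$ agrees with the claim at the root.

For the converse, $y_b$ is accepted from $q^i_b$ and from $q^i_*$. By determinacy, the value of $P$ is witnessed
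by a winning strategy, and so are the values of its negated parts. Place claims along these strategies and $*$
elsewhere. This gives an accepting run.
\end{proof}

To evaluate formulas about $\Sigma$-trees inside the new trees, let $\mn{new}$ be the disjunction of the letters
in $\Lambda$, and let $\vartheta$ be a sentence. Obtain $\cut_\vartheta(v)$ from the subtree at $v$ by turning
each topmost $\Lambda$-node $v'$ into a leaf with letter $\mn h_{\vartheta(v')}$. Obtain $\psi^\vartheta$ from a
sentence $\psi$ over $\Sigma$ by the replacements
\[
\mn h_b\mapsto\mn{new}\wedge(\vartheta=b),\qquad
\dia d\,\cdot\mapsto\neg\mn{new}\wedge\dia d\,\cdot,\qquad
[d]\,\cdot\mapsto\mn{new}\vee[d]\,\cdot.
\]
Then $v$ satisfies $\psi^\vartheta$ iff $\cut_\vartheta(v)$ satisfies $\psi$. If $\psi,\vartheta\in\Lv n$, then
$\psi^\vartheta\in\Lv n$. If $\psi$ mentions no hidden letter, then $\psi^\vartheta$ does not depend on
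$\vartheta$, and we write $\psi^\circ$.

The next lemma shows how bits are shared. A tree in $V_{u,b}$ is checked against only one automaton $B_u$, but a
separator can enforce all the checks at once.

\begin{lemma}\label{lem:sound}
Let $\chi_{u,b},\varphi\in\Lv n$, where $\varphi$ mentions no hidden letter. Assume, for $b=0,1$, that
\begin{itemize}
\item every tree in $L_{u,b}$ satisfies $\chi_{u,b}$, and
\item $\varphi(t)=b$ for every $t\in\bigcup_uL_{u,b}$ that satisfies $\chi_{u,b}$ for all $u\in I$.
\end{itemize}
Then $(V_{u,f(u)})_{u\in I}$ is separable for every surjective $f\colon I\to\{0,1\}$.
\end{lemma}
\begin{proof}
We guess the bit of a gate by applying $\varphi$ to its $0$-children, and we look for a lowest gate at which this
guess is inconsistent. Put
\begin{gather*}
\mn{val}=\mn{Val}(\varphi^\circ),\qquad
\mn{bad}=\mn g\wedge\neg(\dia0\varphi^\circ\leftrightarrow\dia1\mn{val}),\qquad
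\mn{low}=\mn{bad}\wedge\neg\Diamond\EF\mn{bad},\\
\theta_u=\bigl(\neg\EF\mn{bad}\to(\mn{val}=f(u))\bigr)\wedge
\AG\Bigl(\mn{low}\to\bigwedge_{b}\bigl((\dia1\mn{val}=b)\to[0]\chi_{u,b}^{\mn{val}}\bigr)\Bigr).
\end{gather*}
These sentences are in $\Lv n$.

\claim{Claim 1.} If $t\in V_{u,b}$ has no bad node, then $\mn{val}(t)=b$.

\claim{Proof of Claim 1.} We use induction along $\prec$. Consider a topmost gate, with bit $\beta$. Its
$1$-children are in $V_{u,\beta}$, so $\dia1\mn{val}$ has truth value $\beta$ by induction. The gate is not bad,
so $\dia0\varphi^\circ$ has truth value $\beta$ too. Now apply Point~3 of Lemma~\ref{lem:struct}.

\claim{Claim 2.} In an accepting run on a tree in $V_{u,b}$, let $v$ be a low gate with bit $\beta$. Then
$\dia1\mn{val}$ has truth value $\beta$ at $v$, and $\cut_{\mn{val}}(s)\in L_{u,\beta}$ for all $0$-children $s$
of $v$.

\claim{Proof of Claim 2.} No node strictly below $v$ is bad. So Claim~1 applies to the $1$-children of $v$ and to
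the trees that replace hidden leaves in Point~2 of Lemma~\ref{lem:struct}.

\smallskip
By the two claims, every tree in $V_{u,f(u)}$ satisfies $\theta_u$. Suppose that such a tree satisfies $\theta_{u'}$
for all $u'\in I$. As $f$ is surjective, it has a bad node. As it is grounded, it has a low node $v$, say with bit
$\beta$. For each $0$-child $s$ of $v$, the tree $\cut_{\mn{val}}(s)$ is in $L_{u,\beta}$ by Claim~2, and it satisfies
$\chi_{u',\beta}$ for all $u'$ because of the $\theta_{u'}$. Hence $\varphi^\circ(s)=\beta$. Since $v$ has a
$0$-child, both $\dia0\varphi^\circ$ and $\dia1\mn{val}$ have truth value $\beta$ at $v$. So $v$ is not bad, a
contradiction.
\end{proof}

In the other direction, nesting hides the bits one layer at a time.

\begin{lemma}\label{lem:complete}
Let $k\geq1$ and $u_0\in I$. Assume that for all finite $\Phi\subseteq\Tv k$ and $\Psi\subseteq\Tv{k-1}$ there are
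binary trees $t_{u,b}\in L_{u,b}$ with
\[
t_{u,b}\equiv_\Phi t_{u_0,b}\ \text{ for all }u,b,\qquad\text{and}\qquad\pi t_{u_0,0}\equiv_\Psi\pi t_{u_0,1}.
\]
Then the family of all $V_{u,b}$ is $k$-inseparable.
\end{lemma}
\begin{proof}
Fix a finite closed $\Phi\subseteq\Tv k$. We show by induction on $j\leq k$ that for every finite
$\Psi\subseteq\Tv j$ there are binary $x_{u,b}\in V_{u,b}$ with
\[
x_{u,b}\equiv_\Phi x_{u_0,b}\ \text{ for all }u,b,\qquad\text{and}\qquad x_{u_0,0}\equiv_\Psi x_{u_0,1}.
\]
The case $j=k$, $\Psi=\Phi$ is the lemma. For $j=0$, take $x_{u,b}=\mn{const}_b$.

Let $j<k$ and let $\Psi\subseteq\Tv{j+1}$ be finite. Lemma~\ref{lem:diag} gives a closed $\Psi'\subseteq\Tv j$ and a
circuit $P$. Take trees $x_{u,b}$ for $\Psi'$ by induction, and write $x_b$ for $x_{u_0,b}$. Note that
$t[x_0,x_0]=(\pi t)[x_0,x_0]$. By Lemma~\ref{lem:subst} and the assumption, there are binary $t_{u,b}\in L_{u,b}$ with
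\[
t_{u,b}[x_0,x_1]\equiv_\Phi t_{u_0,b}[x_0,x_1]\qquad\text{and}\qquad
t_{u_0,0}[x_0,x_0]\equiv_{\Psi'}t_{u_0,1}[x_0,x_0].
\]
Put $y_{u,b}=\mn g(t_{u,b}[x_{u,0},x_{u,1}],x_{u,b})$. By Lemma~\ref{lem:repl},
\[
t_{u,b}[x_{u,0},x_{u,1}]\equiv_\Phi t_{u,b}[x_0,x_1]\qquad\text{and}\qquad
t_{u_0,b}[x_0,x_1]\equiv_{\Psi'}t_{u_0,b}[x_0,x_0].
\]
Using that lemma again, we get $y_{u,b}\equiv_\Phi y_{u_0,b}$ and $y_{u_0,0}\equiv_{\Psi'}y_{u_0,1}$. Let
$\alpha_0,\alpha_1$ be the valuations that Lemma~\ref{lem:diag} provides for $y_{u_0,0},y_{u_0,1}$. The trees
$P[\alpha_b;y_{u,0},y_{u,1}]$ lie in $V_{u,b}$ by Lemma~\ref{lem:struct}. They satisfy the first requirement by
Lemma~\ref{lem:repl} and the second by the choice of $\alpha_0,\alpha_1$.
\end{proof}

\section{Compression}\label{sec:compress}

We describe large automata by programs. Let $E$ be a deterministic one-tape Turing machine, $w$ a word, $m\geq2$, and
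$N=m^2$. The automaton $A(E,w,m)$ has $\{0,1\}^N$ as its alphabet and as its set of states. A \emph{code} is a bit
string
\[
x=a\,q\,q_0\,q_1\,\kappa\,1^j0^{D-j}\qquad\text{with }a,q,q_0,q_1\in\{0,1\}^N,\ \kappa\in\{0,1\},\ 0\leq j\leq D.
\]
It stands for the rule $q\to a$ if $\kappa=0$, and for $q\xrightarrow{j}a(q_0,q_1)$ if $\kappa=1$. The rules of
$A(E,w,m)$ are those with a code $x$ such that $E$ accepts $(w,x)$ within $2^m$ steps. The \emph{pair} of this automaton
is $(K_0,K_1)$, where $K_b$ is the language of the state $b^N$.

\subsection{Splitting a Run into Checks}

Put $\lambda=m+|E|+|w|$. The Cook--Levin tableau yields a set $F$ of propositional clauses, each with at most four
literals, over variables $Z_1,\dots,Z_T$ with $T\leq2^{O(\lambda)}$. It has two properties.
\begin{itemize}
\item $E$ accepts $(w,x)$ within $2^m$ steps iff $x$, read as an assignment to the first $4N+1+D$ variables, extends to
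a model of $F$.
\item One can compute $T$, and decide whether a given clause is in $F$, in time polynomial in $\lambda$.
\end{itemize}
Indeed, use a further variable for each triple of a time, a tape cell, and a symbol, where symbols may include a machine
state. Clauses derive the first row from $(w,x)$, derive each later symbol from the three above it, and forbid
non-accepting states in the last row.

We encode each node of a tree, together with its rule, by a path of length $T$. Let
$\Gamma=\{\mn c,\mn l,\mn f,\mn v_0,\mn v_1,\mn h_0,\mn h_1\}$. Put $z^\beta_j=\mn v_\beta$ for $j\leq N$, and
$z^\beta_j=\mn h_\beta$ for $N<j\leq T$. So the letter of the node is visible and everything else is hidden. A
\emph{record tree} is a tree in the language of $R_1$ for the following rules, all of priority $0$:
\[
R_j\to\mn c(Y_j,R_{j+1}),\quad Y_j\to z^0_j\mid z^1_j\quad(1\leq j\leq T),\qquad R_{T+1}\to\mn l\mid\mn f(R_1,R_1).
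\]
The nodes in state $R_1$ are its \emph{heads}. They are defined by $\mn{hd}=\dia{1^T}(\mn l\vee\mn f)$. The leaves reached
from a head along $1^{j-1}0$ are its leaves \emph{at position $j$}. There may be several of them, since trees can branch
within one direction. Let $\mn{no}^\beta_j=[1^{j-1}0]\neg z^\beta_j$. The \emph{checks} are:
\begin{enumerate}
\item[(C1)] $\mn{no}^0_j\vee\mn{no}^1_j$, for $j\leq T$;
\item[(C2)] for each clause of $F$, the disjunction of the $\mn{no}^{1-\beta}_j$ over its literals ``$Z_j=\beta$'';
\item[(C3)] $\mn{no}^1_{4N+1}\vee[1^T]\neg\mn l$ \ and \ $\mn{no}^0_{4N+1}\vee[1^T]\neg\mn f$;
\item[(C4)] $\mn{no}^\beta_{(2+d)N+j}\vee[1^Td]\,\mn{no}^{1-\beta}_{N+j}$, for $j\leq N$ and $d,\beta\in\{0,1\}$.
\end{enumerate}
Each check is a disjunction of at most four \emph{obligations} $[\sigma]\neg a$, where $\sigma$ has length at most $2T+1$
and at most two zeros. So checks can be written as bit strings of one length $\ell=O(\lambda)$. For $u\in\{0,1\}^\ell$, let
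$C_u$ be the check written as $u$, or $\top$ if there is none. Let $L_{u,b}$ consist of the record trees such that
\begin{enumerate}
\item[(i)] $C_u$ holds at every head;
\item[(ii)] all leaves of the root at positions $N+1,\dots,2N$ carry $\mn h_b$;
\item[(iii)] each head has a priority $j\leq D$ such that its leaves at positions $4N+2,\dots,4N+1+D$ all agree with
$1^j0^{D-j}$, and on every infinite path the largest priority occurring infinitely often at heads is even.
\end{enumerate}

An automaton $B_u$ for $L_{u,0}$ and $L_{u,1}$ needs states of only $O(\lambda)$ bits. A state stores $u$, the current
position, a guessed priority, a flag for~(ii), and the pending obligations. At each head the automaton uses the guessed
priority and, unless $C_u=\top$, picks one obligation of $C_u$, which it then passes down along $\sigma$. An obligation
expires within the next record, so at most two are pending at any node. All other rules have priority $0$. The rules of
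$B_u$ can be recognized in time polynomial in $\lambda$.

Let $H_b=\bigcap_uL_{u,b}$. By~(ii), $H_0$ and $H_1$ are disjoint. The shape of record trees and Conditions~(i)--(iii) are
local, except for the parity condition. So by~\eqref{eq:acc}, one can compute a sentence of $\Lv2$ that defines $H_b$ among
the trees over $\Gamma$.

\begin{lemma}\label{lem:enc}
Let $(K_0,K_1)$ be the pair of $A(E,w,m)$.
\begin{enumerate}
\item If it is separable, then there is $\varphi\in\Lv n$ without hidden letters such that $\varphi(t)=b$ for all
$t\in H_b$ and $b=0,1$.
\item If it is $k$-inseparable, then for every finite $\Psi\subseteq\Tv k$ there are binary $t_b\in H_b$ with
$\pi t_0\equiv_\Psi\pi t_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $t\in H_b$. By (C1), every head determines an assignment to $Z_1,\dots,Z_T$. By (C2) and~(iii), this assignment
begins with the code of a rule. Form the tree $t'$ of all heads. The letter of a head is its first $N$ bits, and its
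$d$-children are the heads reached along $1^Td$. By (C3) and (C4), the rules form a run on $t'$. By~(ii) it starts from
$b^N$, and by~(iii) it is accepting. So $t'\in K_b$. Take a sentence of $\Lv n$ that is true on $K_1$ and false on $K_0$.
Replace each letter $a$ in it by $\bigwedge_{j\leq N}\dia{1^{j-1}0}\mn v_{a_j}$, each $\dia d$ by $\dia{1^Td}$, and each
$[d]$ by $[1^Td]$. The result $\varphi$ is in $\Lv n$, and it evaluates the original sentence on $t'$.

(2) Take a binary $t'\in K_b$ with an accepting run. For each node, choose an accepted code of its rule and extend it to a
model of $F$. Writing these assignments into records gives a binary $t\in H_b$. The tree $\pi t$ is the image of $t'$ under
a substitution that depends on neither the run nor $b$. Now apply Lemma~\ref{lem:subst}.
\end{proof}

\subsection{Recombining the Checks}

\begin{lemma}[Compression]\label{lem:comp}
For all $E,w,m$ there is an automaton $\mathrm{Comp}(E,w,m)$ with two distinguished states whose languages $(K_0',K_1')$
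relate as follows to the pair $(K_0,K_1)$ of $A(E,w,m)$.
\begin{enumerate}
\item If $(K_0,K_1)$ is separable, then so is $(K_0',K_1')$.
\item $(K_0',K_1')$ is $0$-inseparable. It is $(k+1)$-inseparable if $(K_0,K_1)$ is $k$-inseparable.
\item The states and letters have names of length $O(\lambda)$. Given $E,w,m$, the distinguished states can be computed,
and the rules recognized, in time polynomial in $\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a nonempty bit string $u$, let $f(u)$ be its last bit. We define families $(G^i_u)_{u\in\{0,1\}^i}$ for
$i=\ell,\ell-1,\dots,1$. First apply the gate construction to the automata $B_u$ above, and put $G^\ell_u=V_{u,f(u)}$. For
$i<\ell$, apply it with $I=\{0,1\}^i$ and $L_{u,b}=G^{i+1}_{ub}$, where the automaton for $u$ is the union of those for $u0$
and $u1$. No hidden letters occur in these later steps. Again put $G^i_u=V_{u,f(u)}$. The final automaton is the union of
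the two automata of step $1$, and $K_b'=G^1_b$.

(1) Let $(K_0,K_1)$ be separable. In step $\ell$, use Lemma~\ref{lem:sound} with $\chi_{u,b}=\AG(\mn{hd}\to C_u)$ and the
sentence $\varphi$ from Lemma~\ref{lem:enc}. Its assumptions hold because a tree in some $L_{u,b}$ that passes all checks is
in $H_b$. So the family of step $\ell$ is separable. If the family of step $i+1$ is separated by sentences $\chi_{u,b}$ for
$G^{i+1}_{ub}$, then Lemma~\ref{lem:sound} applies in step $i$ with $\varphi=\bigwedge_u\chi_{u,1}$.

(2) The first claim holds because $K_b'$ contains a leaf $\mn{const}_b$. Let $(K_0,K_1)$ be $k$-inseparable. In step $\ell$,
apply Lemma~\ref{lem:complete} with $k+1$ in place of $k$. For $t_{u,b}$ take the tree $t_b\in H_b$ from
Lemma~\ref{lem:enc}, which is the same for all $u$. So the family of step $\ell$ is $(k+1)$-inseparable. Each later step
preserves this property, again by Lemma~\ref{lem:complete}.

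(3) The states are those of the $B_u$ and six more for each nonempty $u$ of length at most $\ell$. The letters come from
$\Gamma$ and from $\ell$ copies of $\Lambda$. Every rule is a rule of some $B_u$, one of the displayed rules of the gate
construction, or a copy of such a rule made for a hidden leaf. Each case can be recognized in polynomial time.
\end{proof}

\subsection{The Fixed Point}

\begin{theorem}\label{thm:fix}
From a Turing machine $M$ one can compute $E,w,m$ such that the pair of $A(E,w,m)$ is separable if $M$ halts on the empty
input, and is $k$-inseparable for all $k$ otherwise.
\end{theorem}
\begin{proof}
Let $E$ be the following machine. Its input is $(w,x)$, where $w=\langle E',M,1^m\rangle$ for machines $E',M$. If $M$ halts
within $m$ steps, it rejects. Otherwise it considers
\[
\mathrm{Comp}(E',\langle E',M,1^{m+1}\rangle,m+1).
\]
It rejects if the names in this automaton do not fit into $m^2-2$ bits. If they fit, it renames the two distinguished states
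to $0^{m^2}$ and $1^{m^2}$, and all other states and all letters to words of length $m^2$ that begin with $01$. It accepts
iff $x$ is a code of a rule of the renamed automaton. By Lemma~\ref{lem:comp}, $E$ runs in polynomial time. There is no
circularity here, since $E'$ is part of the input.

Now put $w_m=\langle E,M,1^m\rangle$ and $A_m=A(E,w_m,m)$. If $m\geq|M|$, then $|w_{m+1}|=O(m)$. So there is a constant $c$,
independent of $M$, such that for all $m\geq m_0:=\max(|M|,c)$ the names fit and $E$ decides every code within $2^m$ steps.
Consequently, for $m\geq m_0$:
\begin{itemize}
\item if $M$ halts within $m$ steps, then $A_m$ has no rules;
\item otherwise $A_m$ is $\mathrm{Comp}(E,w_{m+1},m+1)$, up to renaming and unused states and letters.
\end{itemize}
Suppose that $M$ halts. For large $m$ both languages of $A_m$ are empty, hence separable. By Point~1 of Lemma~\ref{lem:comp}
and downward induction, the pair of $A_{m_0}$ is separable. Suppose that $M$ does not halt. By Point~2 and induction on $k$,
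the pairs of all $A_m$ with $m\geq m_0$ are $k$-inseparable. So $(E,w_{m_0},m_0)$ is as required.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

Throughout this section, $M$ is a Turing machine and $(K_0,K_1)$ is the pair given by Theorem~\ref{thm:fix}.

\subsection{Interpolants}

\begin{proof}[Proof of Theorem~\ref{thm:int}]
For $b=0,1$, take a fresh proposition for each rule of the automaton. Let $\mn{Run}_b$ say that every reachable node has
exactly one letter and one rule, and that these rules form an accepting run from $b^N$. By~\eqref{eq:acc} we can choose
$\mn{Run}_b\in\Lv2$. The common propositions of the two sentences are the letters. A tree is in $K_b$ iff it can be expanded
to a model of $\mn{Run}_b$. So the interpolants for $\mn{Run}_1\Rightarrow\neg\mn{Run}_0$ are exactly the sentences over the
letters that are true on $K_1$ and false on $K_0$. By Theorem~\ref{thm:fix} and Lemma~\ref{lem:tests}, there is one in
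$\Lv n$ iff $M$ halts.
\end{proof}

\subsection{Explicit Definitions}

Let $n\geq2$, and let $\chi_0,\chi_1\in\Lv2$ define the sets $H_0,H_1$ that belong to $(K_0,K_1)$. We work over the alphabet
$(\Gamma\setminus\{\mn h_0,\mn h_1\})\cup\Lambda$, which does not depend on $M$, and one further proposition $p$. Let
$\mn{One}$ say that every reachable node has exactly one letter, and put
\[
\mn{Def}(p)=\mn{One}\wedge\neg\mn{Inf}(\top,\mn g)\wedge
\AG\bigl(p\leftrightarrow\mn{Val}(\chi_1^p)\bigr)\wedge
\AG\bigl(\mn g\to[0](\chi_0^p\vee\chi_1^p)\bigr).
\]
This sentence is in $\Lv n$. Its second conjunct says that the tree is grounded. The truth of $\mn{Val}(\chi_1^p)$ at $v$
depends only on the values of $p$ at nodes $v'\prec v$. So on a grounded tree, the equation
\begin{equation}\label{eq:rec}
p\leftrightarrow\mn{Val}(\chi_1^p)
\end{equation}
has exactly one solution. In particular, $\mn{Def}(p)$ implicitly defines $p$. Call a tree \emph{good} if $\mn{Def}(p)$ holds
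for this solution, and call the truth value of $p$ at the root its \emph{value}.

\begin{lemma}\label{lem:final}
\begin{enumerate}
\item If $M$ halts, then there is $\mn{val}\in\Lv n$ over the letters such that
$\mn{Def}(p)\models\AG(p\leftrightarrow\mn{val})$.
\item If $M$ does not halt, then for every finite set $\Phi$ of tests there are good binary trees $x_0\equiv_\Phi x_1$ with
values $0$ and $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take $\varphi$ from Lemma~\ref{lem:enc}, and let $\mn{val}=\mn{Val}(\varphi^\circ)$. In a tree that satisfies
$\mn{Def}(p)$, every $0$-child $s$ of a gate has $\cut_p(s)\in H_0\cup H_1$. So $\chi_1^p$ and $\varphi^\circ$ agree at $s$.
Hence $\mn{Val}(\chi_1^p)$ and $\mn{val}$ agree everywhere.

(2) By induction on $k$, we find such trees with roots in $\Lambda$ for every finite $\Phi\subseteq\Tv k$. For $k=0$, take
$x_b=\mn{const}_b$. For $\Phi\subseteq\Tv{k+1}$, take $\Psi$ and $P$ from Lemma~\ref{lem:diag}, and $x_0\equiv_\Psi x_1$ by
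induction. By Lemmas~\ref{lem:enc} and~\ref{lem:subst}, there are binary $t_b\in H_b$ with
$t_0[x_0,x_0]\equiv_\Psi t_1[x_0,x_0]$. Put $y_b=\mn g(t_b[x_0,x_1],\mn{const}_0)$. By Lemma~\ref{lem:repl},
$y_0\equiv_\Psi y_1$. Lemma~\ref{lem:diag} now gives $\equiv_\Phi$-equivalent trees $P[\alpha_b;y_0,y_1]$ with
$P(\alpha_b)=b$.

These trees are grounded. On each copy of $x_\beta$, the solution of~\eqref{eq:rec} is the solution for $x_\beta$. So
$\cut_p$ maps the $0$-child of a copy of $y_\beta$ to $t_\beta$, which lies in $H_\beta$ and not in $H_{1-\beta}$. It follows
that both trees are good and that their values are $P(\alpha_0)$ and $P(\alpha_1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:def}]
By Lemmas~\ref{lem:final} and~\ref{lem:tests}, $p$ has an explicit definition in $\Lv n$ under $\mn{Def}(p)$ iff $M$ halts.
\end{proof}

\subsection{Alternation Depth}

\begin{proof}[Proof of Theorem~\ref{thm:expr}]
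We first define $p$ explicitly, at the cost of one alternation. Obtain $F^+(X,Y)$ from $\mn{Val}(\chi_1^p)$, and $F^-(X,Y)$
from its negation, by replacing $p$ with $X$ and $\neg p$ with $Y$. Both formulas are monotone in $X$ and $Y$, and their truth
at $v$ depends only on $X$ and $Y$ at nodes $v'\prec v$. By induction along $\prec$, on a grounded tree the system
\begin{equation}\label{eq:sys}
X=F^+(X,Y),\qquad Y=F^-(X,Y)
\end{equation}
has the single solution $(p,\neg p)$, where $p$ solves~\eqref{eq:rec}. The first component of its least solution is defined by
\[
\delta=\mu X.\,F^+\bigl(X,\ \mu Y.\,F^-(X,Y)\bigr).
\]
A $\sqsubset^+$-chain in $\delta$ consists of some of the $\mu$-variables $X,Y$, followed by a chain inside a single copy of
$F^+$ or $F^-$. So $\delta\in\Lv{n+1}$. Therefore
\[
\Theta=\mn{Def}(\delta)\wedge\delta
\]
is in $\Lv{n+1}$ too, and it defines the good trees of value $1$.

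If $M$ halts, then by Point~1 of Lemma~\ref{lem:final} the same trees are defined by $\mn{Def}(\mn{val})\wedge\mn{val}$. This
sentence is in $\Lv n$, and by bisimulation invariance it is equivalent to $\Theta$ on all Kripke structures. If $M$ does not
halt, then by Point~2 no test agrees with $\Theta$ on all binary trees. By Lemma~\ref{lem:tests}, no sentence of $\Lv n$ does.
\end{proof}

\section{Some Consequences}\label{sec:cons}

A computable bound on the size of the formulas sought would turn exhaustive search into a decision procedure. This gives the
following.

\begin{corollary}
In each of Theorems~\ref{thm:expr}--\ref{thm:def}, no computable function of the input bounds the size of a smallest
solution in $\Lv n$, when there is one.
\end{corollary}

The results do not depend on the particular semantics we have chosen.

\begin{corollary}
Theorems~\ref{thm:expr}--\ref{thm:def} also hold for the $\mu$-calculus with a single modality, over finite Kripke structures,
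and over binary trees.
\end{corollary}
\begin{proof}
For a single modality $\Diamond$, take a new shared proposition $\mn r$. Read $\dia1\psi$ as $\Diamond(\mn r\wedge\psi)$ and
$\dia0\psi$ as $\Diamond(\neg\mn r\wedge\psi)$. This preserves entailments and alternation depth, which covers the halting
case. In the other case, let $\mn r$ hold exactly at the $1$-children of our binary trees. Lemma~\ref{lem:tests} still holds,
because a test can remember the last direction. Entailment over finite structures coincides with entailment by the finite model
property~\cite{BW}. Finally, all trees used in the non-halting case are binary.
\end{proof}

Over infinite binary trees, $\Lv1$ has the same expressive power as weak monadic second-order logic~\cite{MSS,AN}. Disjoint
B\"uchi languages can always be separated in this logic~\cite{Rabin}. For arbitrary regular languages the question cannot be
decided.

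\begin{corollary}
It is undecidable whether two regular languages of infinite binary trees can be separated by a sentence of weak monadic
second-order logic.
\end{corollary}
\begin{proof}
Use Theorem~\ref{thm:fix} with $n=1$. Restrict $K_0$ and $K_1$ to binary trees, and attach two infinite trees with a blank
letter to every leaf. The resulting languages are effectively regular. If $M$ halts, relativize the separator to the non-blank
nodes. If $M$ does not halt, then by Lemma~\ref{lem:subst} the padded pair is still $k$-inseparable for all $k$.
\end{proof}

\section{Conclusion}

We have shown that the alternation depth needed for a property, an interpolant, or an explicit definition in the modal
$\mu$-calculus cannot be computed. Two neighbouring questions are not answered by our method. The first is
$\Lv1$-expressibility. Our reduction from separation to expressibility has to say that a tree is grounded, and this takes
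alternation depth $2$. The second is membership in $\Sigma_n$ and $\Pi_n$. The least and the greatest solution
of~\eqref{eq:sys} coincide on grounded trees, so the sentence $\Theta$ always has equivalents in both $\Sigma_{n+1}$ and
$\Pi_{n+1}$. An undecidability proof for those classes would need a way of hiding bits that does not rest on well-founded
nesting. It would also be interesting to know whether the compression extends through the countable ordinals, which would bear
on the separation of regular tree languages by Borel sets.

\begin{thebibliography}{99}\small
\bibitem{Arnold} A.~Arnold. The $\mu$-calculus alternation-depth hierarchy is strict on binary trees. \emph{RAIRO Theor. Inform. Appl.} 33, 1999.
\bibitem{AN} A.~Arnold and D.~Niwi\'nski. Fixed point characterization of weak monadic logic definable sets of trees. In \emph{Tree Automata and Languages}, 1992.
\bibitem{AJMOW} A.~Artale, J.~C. Jung, A.~Mazzullo, A.~Ozaki, and F.~Wolter. Living without Beth and Craig: Definitions and interpolants in description and modal logics with nominals and role inclusions. \emph{ACM Trans. Comput. Log.} 24, 2023. arXiv:2007.02736.
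\bibitem{Boj} M.~Boja\'nczyk. It is undecidable if two regular tree languages can be separated by a deterministic tree-walking automaton. arXiv:1703.04997, 2017.
\bibitem{Bradfield} J.~Bradfield. The modal mu-calculus alternation hierarchy is strict. \emph{Theor. Comput. Sci.} 195, 1998.
\bibitem{BW} J.~Bradfield and I.~Walukiewicz. The mu-calculus and model checking. In \emph{Handbook of Model Checking}, Springer, 2018.
\bibitem{CS} L.~Clemente and M.~Skrzypczak. Deterministic and game separability for regular languages of infinite trees. In \emph{ICALP}, 2021.
\bibitem{CKLV} T.~Colcombet, D.~Kuperberg, C.~L\"oding, and M.~Vanden Boom. Deciding the weak definability of B\"uchi definable tree languages. In \emph{CSL}, 2013.
\bibitem{DH} G.~D'Agostino and M.~Hollenberg. Logical questions concerning the $\mu$-calculus: Interpolation, Lyndon and \L o\'s--Tarski. \emph{J. Symb. Log.} 65, 2000.
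\bibitem{DL} G.~D'Agostino and G.~Lenzi. On modal $\mu$-calculus with explicit interpolants. \emph{J. Appl. Log.} 4, 2006.
\bibitem{DRS} B.~Durand, A.~Romashchenko, and A.~Shen. Fixed-point tile sets and their applications. \emph{J. Comput. Syst. Sci.} 78, 2012.
\bibitem{EJ} E.~A. Emerson and C.~S. Jutla. Tree automata, mu-calculus and determinacy. In \emph{FOCS}, 1991.
\bibitem{EL} E.~A. Emerson and C.-L. Lei. Efficient model checking in fragments of the propositional mu-calculus. In \emph{LICS}, 1986.
\bibitem{FMS} A.~Facchini, F.~Murlak, and M.~Skrzypczak. Index problems for game automata. \emph{ACM Trans. Comput. Log.} 17, 2016.
\bibitem{MIP} Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright, and H.~Yuen. $\mathrm{MIP}^*=\mathrm{RE}$. arXiv:2001.04383, 2020.
\bibitem{JK} J.~C. Jung and J.~Ko\l odziejski. Modal separation of fixpoint formulae. In \emph{STACS}, 2025.
\bibitem{JKW} J.~C. Jung, J.~Ko\l odziejski, and F.~Wolter. Computation and size of interpolants for hybrid modal logics. arXiv:2602.15821, 2026.
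\bibitem{JW} J.~C. Jung and F.~Wolter. Living without Beth and Craig: Definitions and interpolants in the guarded and two-variable fragments. In \emph{LICS}, 2021.
\bibitem{Kop} E.~Kopczy\'nski. Invisible pushdown languages. In \emph{LICS}, 2016.
\bibitem{Kozen} D.~Kozen. Results on the propositional $\mu$-calculus. \emph{Theor. Comput. Sci.} 27, 1983.
\bibitem{KWZ} A.~Kurucz, F.~Wolter, and M.~Zakharyaschev. From interpolating formulas to separating languages and back again. arXiv:2508.12805, 2025.
\bibitem{KW} R.~K\"usters and T.~Wilke. Deciding the first level of the $\mu$-calculus alternation hierarchy. In \emph{FSTTCS}, 2002.
\bibitem{Lenzi} G.~Lenzi. A hierarchy theorem for the $\mu$-calculus. In \emph{ICALP}, 1996.
\bibitem{MNY} A.~Marks, S.~S. Nezhadi, and H.~Yuen. The recursive compression method for proving undecidability results. Manuscript, 2024.
\bibitem{MV} J.~Marti and Y.~Venema. Focus-style proof systems and interpolation for the alternation-free $\mu$-calculus. arXiv:2103.01671, 2021.
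\bibitem{MSS} D.~E. Muller, A.~Saoudi, and P.~E. Schupp. Alternating automata, the weak monadic theory of trees and its complexity. \emph{Theor. Comput. Sci.} 97, 1992.
\bibitem{Niw} D.~Niwi\'nski. On fixed-point clones. In \emph{ICALP}, 1986.
\bibitem{Otto} M.~Otto. Eliminating recursion in the $\mu$-calculus. In \emph{STACS}, 1999.
\bibitem{Rabin} M.~O. Rabin. Weakly definable relations and special automata. In \emph{Mathematical Logic and Foundations of Set Theory}, 1970.
\bibitem{SA} L.~Santocanale and A.~Arnold. Ambiguous classes in $\mu$-calculi hierarchies. \emph{Theor. Comput. Sci.} 333, 2005.
\bibitem{SW} M.~Skrzypczak and I.~Walukiewicz. Deciding the topological complexity of B\"uchi languages. In \emph{ICALP}, 2016.
\bibitem{Wilke} T.~Wilke. Alternating tree automata, parity games, and modal $\mu$-calculus. \emph{Bull. Belg. Math. Soc. Simon Stevin} 8, 2001.
\bibitem{WZ} F.~Wolter and M.~Zakharyaschev. Interpolant existence is undecidable for two-variable first-order logic with two equivalence relations. In \emph{Description Logics}, 2024.
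\end{thebibliography}

\end{document}
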